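# Level varieties of semisimple local systems, and uniform open image theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a smooth complex variety carry a $p$-adic local system whose monodromy group has semisimple Lie algebra. We prove that all but finitely many of its level varieties dominate a positive-dimensional variety of general type. This settles Cadoret's geometric problem on level varieties for semisimple monodromy, in every dimension. The same method shows that a higher rank irreducible Hermitian symmetric domain has only finitely many quotients not of general type by subgroups of finite index in a given lattice. We deduce that the Bombieri–Lang conjecture implies a uniform open image theorem over bases of any dimension. It therefore implies the finiteness conjectures of Coleman and Shafarevich, and the uniform boundedness of torsion on abelian varieties.

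## 1. Introduction

### The problem

Let $X$ be a smooth variety, and let $\rho:\pi_1^{\text{ét}}(X)\to \mathrm{GL}_r(\mathbb Q_p)$ be continuous with image $G$. Each open subgroup $U\subset G$ defines a connected finite étale cover $X_U\to X$, called a *level variety*. Over a number field, a point with small Galois image lifts to a level variety of large degree.

Cadoret [Ca1] conjectured that points with non-open Galois image are sparse. Modulo the Bombieri–Lang conjecture, she reduced this to a conjecture on the geometry of level varieties.

Say that a variety *has a quotient of general type* if it admits a dominant rational map to a positive-dimensional variety of general type. We treat the geometric problem in the following form:

> If $\operatorname{Lie}G$ is semisimple, does $X_U$ have a quotient of general type once $[G:U]$ is large?

The hypothesis holds for the cohomology of every smooth projective family. We write (BL) for the Bombieri–Lang conjecture: rational points are not Zariski dense on a positive-dimensional variety of general type over a number field.

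### Previous results

* Cadoret and Tamagawa [CT] solved the problem for curves, even for perfect Lie algebras. They deduced an unconditional uniform open image theorem over curves. Cadoret [Ca2] treated products of two curves.
* Abramovich and Várilly-Alvarado [AV] treated *full* level structures on subvarieties of $\mathcal A_g$. Brunebarbe [Br1, Br2] made this uniform and extended it to full level structures on variations of Hodge structure.
* Borisov [Bo] proved that only finitely many finite-index subgroups of $\mathrm{Sp}_4(\mathbb Z)$ give threefolds not of general type.
* Cadorel, Deng and Yamanoi [CDY] proved that semisimple local systems produce quotients of *logarithmic* general type. This does not constrain rational points.
* Assuming (BL), [AV] bounds full $p$-power level structures over a fixed number field. Turcas [Tu] recently showed that (BL) implies Serre's uniformity for elliptic curves.
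* Coleman's conjecture is known for CM abelian varieties and in one-parameter families; see [OSZ].

### New results

Theorems A and B and Corollary C are unconditional.

**Theorem A.** *Let $X$ be a smooth complex variety, and let $\rho:\pi_1^{\text{ét}}(X)\to\mathrm{GL}_r(\mathbb Q_p)$ be continuous with image $G$. Suppose $\operatorname{Lie}G$ is semisimple. Then $X_U$ has a quotient of general type for all but finitely many open subgroups $U\subset G$.*

The local system need not come from geometry, and $U$ need not be normal or torsion-free. "Semisimple" cannot be weakened to "perfect" (Remark 5.3).

Theorem A follows from a criterion for discrete groups. For a finite-index subgroup $\Lambda'\subset\Lambda$ and $\sigma\in\Lambda$, let $\operatorname{fix}(\sigma,\Lambda')$ be the proportion of points of $\Lambda/\Lambda'$ fixed by $\sigma$.

**Theorem B.** *Let $X$ be a smooth complex variety and $\mathfrak g\ne0$ a complex semisimple Lie algebra. Let $\rho:\pi_1(X)\to\operatorname{Aut}(\mathfrak g)$ have image $\Lambda$, whose Zariski closure contains $\operatorname{Aut}(\mathfrak g)^\circ$. There are a finite set $\Sigma\subset\Lambda\setminus\{1\}$ and $\varepsilon>0$ with the following property. If $\Lambda'\subset\Lambda$ has finite index and*
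$$\operatorname{fix}(\sigma,\Lambda')\le\varepsilon\qquad\text{for all }\sigma\in\Sigma,$$
*then the corresponding cover $X_{\Lambda'}$ has a quotient of general type. If $\rho$ is big (see §2), then $X_{\Lambda'}$ itself is of general type.*

**Corollary C.** *Let $\mathcal D$ be an irreducible bounded symmetric domain of rank at least $2$, and let $\Lambda\subset\operatorname{Aut}(\mathcal D)^\circ$ be a lattice. Then $\Lambda'\backslash\mathcal D$ is of general type for all but finitely many finite-index subgroups $\Lambda'\subset\Lambda$.*

In particular, Borisov's theorem holds for $\mathrm{Sp}_{2g}(\mathbb Z)$ for every $g\ge2$. (For $g\ge7$, $\mathcal A_g$ is already of general type.)

**Theorem D.** *Assume* (BL). *Let $X$ be a smooth geometrically connected variety over a number field $k$. Let $\rho:\pi_1^{\text{ét}}(X)\to\mathrm{GL}_r(\mathbb Q_p)$ be continuous with image $\Pi$. Suppose that $\overline\Pi=\rho(\pi_1^{\text{ét}}(X_{\bar k}))$ has semisimple Lie algebra. For each $d$ there are a dense open $X^\circ\subset X$ and a constant $C$ such that*
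$$[\Pi:\Pi_x]\le C$$
*for all closed points $x\in X^\circ$ with $[k(x):k]\le d$. Here $\Pi_x$ is the image of the absolute Galois group of $k(x)$.*

**Corollary E.** *Assume* (BL), *and fix $g$ and $d$.*

1. *Consider a smooth projective family with geometrically connected fibres, over a scheme of finite type over a number field. The geometric fibres over points of degree at most $d$ have only finitely many Néron–Severi groups, up to isomorphism preserving intersection forms.*
2. *(Coleman's conjecture.) Only finitely many rings occur as $\operatorname{End}(A_{\bar K})$, for $A$ an abelian variety of dimension $g$ over a number field $K$ of degree at most $d$.*
3. *For such $A$, the order of $A(K)_{\rm tors}$ is bounded in terms of $g$ and $d$. So is the minimal degree of an isogeny from $A$ to any $K$-isogenous abelian variety.*
4. *(Conjectures of Shafarevich and Várilly-Alvarado.) K3 surfaces $Y$ over number fields $K$ of degree at most $d$ have only finitely many lattices $\mathrm{NS}(Y_{\bar K})$. The order of $\mathrm{Br}(Y)/\operatorname{im}\mathrm{Br}(K)$ is bounded in terms of $d$.*

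Turcas [Tu, §1.4] reports that on 7 December 2026 Alpöge announced, without accompanying proofs, several Diophantine conjectures including (BL). I do not use this announcement and have not examined its full list of statements. Any proof of (BL) makes Theorem D and Corollary E unconditional.

### The method

The key idea is that of [AV], which goes back to Mumford [Mu]. If $K+D$ is big, so is $K+(1-\epsilon)D$, and high ramification along $D$ turns this into bigness of the canonical class of a cover.

That argument needs high ramification on every sheet. For general $U$, some sheets are unramified along the boundary, and torsion in $U$ creates further obstructions. We show that high ramification on *most* sheets suffices. All obstructions lie over finitely many divisors on one fixed model of $X$. They impose a number of conditions proportional to the number of bad sheets.

Counting obstructions to extending pluricanonical forms is a classical device of Tai [Ta]; see also [Bo]. Fixed-point estimates and the Frattini argument used below appear for curves in [CT]. Fixed-point ratios are applied to branch divisors of orthogonal modular varieties in [LW].

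## 2. Conventions and quoted results

Varieties are integral and quasi-projective. In §§2–6 they are complex, and $\pi_1$ is the topological fundamental group.

Let $\rho$ be a homomorphism defined on $\pi_1(X)$. The *monodromy* of a closed subvariety $W\subset X$ is the image under $\rho$ of $\pi_1$ of the normalization of $W$. We call $\rho$ *big* if every positive-dimensional $W$ not contained in a certain countable union of proper closed subsets has infinite monodromy. Bigness passes to finite étale covers. It also passes to an extension of $\rho$ to a smooth variety containing $X$ as an open subset.

We use two substantial theorems.

**(K)** (Kollár [Ko, 3.5–3.6].) *Let $X$ be normal. There are a dominant rational map $s:X\dashrightarrow T$ with irreducible general fibre, and countably many proper closed subsets $\Theta_i\subset X$, with the following property. A closed subvariety contained in no $\Theta_i$ is contracted to a point by $s$ if and only if its monodromy is finite.*

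**(CDY)** ([CDY, Theorem A].) *A normal complex quasi-projective variety with a big, Zariski dense representation of $\pi_1$ in a semisimple complex algebraic group is of log general type.*

For variations of Hodge structure with generically injective period map, log general type is due to Zuo [Zu]. That is the input used in [AV].

### Valuations

Let $n=\dim X$. A *divisorial valuation* $v$ of $\mathbb C(X)$ is the order of vanishing along a prime divisor $E$ on a smooth birational model. A small loop around a general point of $E$ gives an element $\lambda_v$ of $\Lambda=\rho(\pi_1X)$, well defined up to conjugacy. We call it the monodromy of $v$, and write $o(v)\le\infty$ for its order.

Consider the cover $X_{\Lambda'}$. The points above a general point of $E$ correspond to the cycles of $\lambda_v$ on $\Lambda/\Lambda'$. The ramification indices are the cycle lengths.

For a nonzero rational $m$-canonical form $\omega$, put
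$$a_v(\omega)=1+\frac{\operatorname{ord}_E\omega}{m}.$$
Thus $\omega$ is regular on a smooth projective model if $a_v(\omega)\ge1$ for all $v$.

In a finite extension of function fields, divisorial valuations restrict to multiples of divisorial valuations. If $w$ lies over $v$ with ramification index $e_w$, the Hurwitz formula gives
$$a_w(\omega)=e_w\,a_v(\omega).\tag{1}$$

## 3. Forms with controlled poles

In §§3–4 we keep the hypotheses of Theorem B.

**Lemma 3.1.** *It suffices to prove Theorem B when $\rho$ is big.*

*Proof.* First, $\Lambda$ has no nontrivial finite normal subgroup. Such a subgroup is centralized by a finite-index subgroup of $\Lambda$, hence by $\operatorname{Aut}(\mathfrak g)^\circ$. An automorphism of $\mathfrak g$ commuting with $\operatorname{ad}\mathfrak g$ is trivial.

Take $s$ as in (K). After shrinking, $s:X^\circ\to T$ is a smooth morphism of smooth varieties, and a topological fibre bundle with connected fibres. The group $\pi_1(X^\circ)$ still surjects onto $\Lambda$.

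The monodromy of a very general fibre is finite and normal in $\Lambda$, hence trivial. So $\rho$ descends to a surjection $\tau:\pi_1(T)\to\Lambda$. Since $\Lambda$ is infinite, $\dim T>0$.

Let $W\subset T$ be a positive-dimensional subvariety through a very general point. The closure of $s^{-1}(W)$ is irreducible, lies in no $\Theta_i$, and is not contracted. It therefore has infinite monodromy, and so does $W$. Thus $\tau$ is big. Finally, $X_{\Lambda'}$ dominates $T_{\Lambda'}$. ∎

The next lemma is a form of the familiar reduction to infinite monodromy at infinity.

**Lemma 3.2.** *Let $Z$ be smooth, and let $\rho$ map $\pi_1(Z)$ to a torsion-free group. There are a smooth projective compactification $\bar Z$ and a simple normal crossings (snc) divisor $D\subset\bar Z\setminus Z$ such that:*

* *$\rho$ extends to $\bar Z\setminus D$;*
* *every divisorial valuation with centre contained in $D$ has nontrivial monodromy.*

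*Proof.* Start with a smooth projective compactification $Z_1$ with snc boundary $\sum_{i\in I}D_i$. For $z\in Z_1$, let $I_z$ index the components through $z$. The local fundamental group of $Z$ at $z$ is $\mathbb Z^{I_z}$.

The kernel $N_z$ of the local monodromy is saturated, because the target is torsion-free. So $N_z$ is the common kernel of finitely many integral linear forms on $\mathbb Z^{I_z}$. It is constant along connected strata, so finitely many forms suffice for all $z$.

View each such form $\ell$ in $\mathbb Z^I$, extending by zero. Write $\ell=\ell^+-\ell^-$ for its positive and negative parts, and put
$$J_\ell=\mathcal O\Big(-\sum\ell_i^+D_i\Big)+\mathcal O\Big(-\sum\ell_i^-D_i\Big).$$
These ideals are trivial on $Z$. Choose a smooth projective $\bar Z$ with a birational morphism $\mu:\bar Z\to Z_1$ that is an isomorphism over $Z$, such that the boundary is snc and all the $J_\ell$ become invertible.

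Let $D$ be the union of the boundary components with nontrivial monodromy. Loops around the other components lie in $\ker\rho$, so $\rho$ extends to $\bar Z\setminus D$.

Let $u$ be a divisorial valuation with centre in $D$. Take a general point $z'$ of the centre, and put $z=\mu(z')$. Let $E_1,\dots,E_s$ be the boundary components through $z'$. Set
$$c_j=u(E_j)\ge0,\qquad \nu_j=(\operatorname{ord}_{E_j}\mu^*D_i)_{i\in I_z}.$$
In $\mathbb Z^{I_z}$, the loop around $E_j$ has class $\nu_j$, and the loop of $u$ has class $\sum c_j\nu_j$.

Let $\ell$ be one of the forms defining $N_z$. The pullback of $J_\ell$ is principal at $z'$, so one of its two monomial generators divides the other there. Hence the numbers $\ell(\nu_j)$ are all nonnegative or all nonpositive.

Suppose $u$ has trivial monodromy. Then $\sum c_j\ell(\nu_j)=0$ for each such $\ell$, so $\nu_j\in N_z$ whenever $c_j>0$. But $c_j>0$ for some component $E_j$ of $D$, and that component has nontrivial monodromy. This is a contradiction. ∎

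**Proposition 3.3.** *Suppose $\rho$ is big. There are $m\ge1$ and a finite-dimensional space $V$ of rational $m$-canonical forms on $X$ such that:*

1. *the ratios of elements of $V$ generate a field of transcendence degree $n$;*
2. *for every divisorial valuation $v$, the number $a(v)=\min_{0\ne\omega\in V}a_v(\omega)$ satisfies $a(v)>0$ and $a(v)\ge1/o(v)$.*

*Proof.* By Selberg's lemma, $\Lambda$ has a torsion-free normal subgroup $\Lambda_0\subset\operatorname{Aut}(\mathfrak g)^\circ$ of finite index. Put $Z=X_{\Lambda_0}$ and $\Gamma=\Lambda/\Lambda_0$. Take $(\bar Z,D)$ as in Lemma 3.2.

The extended representation on $\bar Z\setminus D$ is big and Zariski dense in $\operatorname{Aut}(\mathfrak g)^\circ$. By (CDY), $K_{\bar Z}+D$ is big. So for some $m_0$ there are forms
$$\eta_0,\dots,\eta_n\in H^0\big(\bar Z,\ m_0(K_{\bar Z}+D)-D\big)$$
such that $\eta_1/\eta_0,\dots,\eta_n/\eta_0$ are algebraically independent.

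Call a rational pluricanonical form $\eta$ on $Z$ *admissible* if it is zero, or if

* $a_u(\eta)>0$ for every divisorial valuation $u$, and
* $a_u(\eta)\ge1$ whenever $u$ has trivial monodromy.

Each $\eta_i$ is admissible. If the centre of $u$ is not contained in $D$, then $\eta_i$ is regular at its generic point, so $a_u(\eta_i)\ge1$. Otherwise $u$ has nontrivial monodromy. In that case $a_u(\eta_i)\ge u(D)/m_0>0$, since logarithmic forms pull back to logarithmic forms.

Admissibility is preserved by linear combinations of forms of the same degree. It is preserved by products, since $a_u$ of a product is a weighted average. It is also preserved by $\Gamma$, since $u$ and $\gamma u$ have monodromies that are conjugate in $\Lambda$.

Therefore the coefficients of the polynomials
$$\prod_{\gamma\in\Gamma}(\xi\cdot\gamma\eta_0-\gamma\eta_i),\qquad 1\le i\le n,$$
in the variable $\xi$ are admissible $\Gamma$-invariant forms of degree $m=m_0|\Gamma|$. They descend to $X$. Let $V$ be their span. The $i$-th polynomial is nonzero and has $\eta_i/\eta_0$ as a root, which gives (1).

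Let $u$ lie over $v$. Formula (1) gives $a(v)>0$. Suppose $o(v)$ is finite. Then $\langle\lambda_v\rangle\cap\Lambda_0=1$, so $e_u=o(v)$ and $u$ has trivial monodromy. Formula (1) now gives $o(v)a(v)\ge1$. ∎

## 4. Proof of Theorem B

Assume $\rho$ is big, and take $V$ and $a(v)$ from Proposition 3.3.

**Step 1: finitely many valuations matter.** Choose a smooth projective model $\bar X$ on which the sheaf of rational $m$-canonical forms generated by $V$ is a line bundle $M$. Then $M$ is globally generated, and $M^n>0$ by Proposition 3.3(1).

Write $M=m(K_{\bar X}+\Delta)$, where $\Delta=\sum_E(1-a(E))E$. We may assume that $\Delta$ has snc support. For every $v$, the number $a(v)$ is computed by a local generator of $M$ at the centre of $v$. So $a(v)$ is the log discrepancy of $v$ for the pair $(\bar X,\Delta)$.

All coefficients of $\Delta$ are less than $1$. Hence only finitely many divisorial valuations have $a(v)<1$. This follows from [KM, Proposition 2.36], applied to the klt pair formed by $\bar X$ and the positive part of $\Delta$.

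Blow up further so that these valuations are prime divisors $E_1,\dots,E_s$ on $\bar X$. Arrange also that they are components of an snc divisor whose complement is an open subset of $X$.

Put $a_i=a(E_i)$, let $\lambda_i$ be the monodromy of $E_i$, and define
$$\Sigma=\{\lambda_i^e:\ 1\le i\le s,\ \ 1\le e<1/a_i\}.$$
By Proposition 3.3(2), $\lambda_i$ has order at least $1/a_i$. So $1\notin\Sigma$.

Choose an ample, globally generated divisor $A$ such that every $A+E_i$ is globally generated. Put $L=M+mA$, which is ample. Fix $\varepsilon>0$ such that
$$nm\varepsilon\sum_i\frac{L^{n-1}\cdot E_i}{a_i}<M^n.\tag{2}$$
None of these choices depends on $\Lambda'$.

**Step 2: the bad sheets.** Suppose $\operatorname{fix}(\sigma,\Lambda')\le\varepsilon$ for all $\sigma\in\Sigma$. Let $\pi:Y\to\bar X$ be the normalization of $\bar X$ in the function field of $X_{\Lambda'}$. It has degree $\delta=[\Lambda:\Lambda']$.

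The map $\pi$ is étale outside an snc divisor. By Abhyankar's lemma, over a small polydisc each connected component of $Y$ is a quotient of a Kummer cover $t_j=u_j^N$ by a diagonal group of roots of unity. In such a quotient the preimage of $\{t_j=0\}$ is irreducible. Hence the irreducible components of $\pi^{-1}(E_i)$ are pairwise disjoint.

Let $B_i$ be the union of those connected components of the *scheme* $\pi^{-1}(E_i)$ whose ramification index is less than $1/a_i$. Then $B_i$ is an effective Cartier divisor on $Y$, and
$$\mathcal O(B_i)|_{B_i}\cong\pi^*\mathcal O(E_i)|_{B_i}.\tag{3}$$

Let $b_i$ be the degree of $B_i$ over $E_i$. It equals the number of points of $\Lambda/\Lambda'$ lying on cycles of $\lambda_i$ of length less than $1/a_i$. Each such point is fixed by some $\lambda_i^e$ with $1\le e<1/a_i$. Therefore
$$b_i\le\varepsilon\delta/a_i.\tag{4}$$

**Step 3: a sufficient condition for regularity.** A nonzero section $\theta\in H^0(Y,k\pi^*M)$ is a rational $km$-canonical form. Let $w$ be a divisorial valuation of $\mathbb C(Y)$ lying over $v$. Near the centre of $w$, write $\theta=f\omega^k$, with $f$ regular and $\omega$ a local generator of $M$. By (1),
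$$a_w(\theta)=e_w\,a(v)+\frac{w(f)}{km}.$$

If $e_wa(v)\ge1$, then $a_w(\theta)\ge1$. Otherwise $v$ is some $E_i$, and $w$ is a component of $B_i$. In that case $a_w(\theta)\ge1$ provided $\theta$ vanishes along $kmB_i$.

So every section vanishing along $kmB_i$ for each $i$ is a regular $km$-canonical form on a resolution $\tilde Y$ of $Y$.

**Step 4: counting conditions.** Filter by powers of the ideal of $B_i$. By (3), vanishing along $kmB_i$ imposes at most
$$\sum_{j=0}^{km-1}h^0\big(B_i,\ \pi^*(kM-jE_i)\big)$$
linear conditions.

For $0\le j<km$, the class
$$kL-(kM-jE_i)=(km-j)A+j(A+E_i)$$
is globally generated. Its pullback has a section that vanishes at no associated point of $B_i$, and multiplication by that section is injective. So each summand is at most
$$h^0(B_i,k\pi^*L)=b_i\,(L^{n-1}\cdot E_i)\,\frac{k^{n-1}}{(n-1)!}+o(k^{n-1}).$$
Here $Y$ is fixed and $k\to\infty$.

Since $\pi^*M$ is nef and big, $h^0(Y,k\pi^*M)=\delta M^nk^n/n!+o(k^n)$. Combining these estimates with (4) gives
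$$h^0(\tilde Y,kmK_{\tilde Y})\ \ge\ \frac{\delta k^n}{n!}\Big(M^n-nm\varepsilon\sum_i\frac{L^{n-1}\cdot E_i}{a_i}\Big)-o(k^n).$$
The bracket is positive by (2). So $\tilde Y$ is of general type. ∎

## 5. Proof of Theorem A

A compact $p$-adic Lie group has finitely many open subgroups of each index. It also has finitely many maximal open subgroups, because its Frattini subgroup is open [Se, §10.6].

**Lemma 5.1.** *Let $\mathfrak g$ be a semisimple Lie algebra over $\mathbb Q_p$, and let $G\subset\operatorname{Aut}(\mathfrak g)$ be a compact open subgroup. Identify $\operatorname{Lie}G$ with $\mathfrak g$. Let $H\subset G$ be a closed subgroup whose Lie algebra $\mathfrak h$ contains no nonzero ideal of $\mathfrak g$. Then for $1\ne\sigma\in G$, the set $\{y\in G:y^{-1}\sigma y\in H\}$ has Haar measure zero.*

*Proof.* The subgroup $H$ is an analytic submanifold. So this set is locally the common zero set of finitely many convergent power series. The zero set of a nonzero power series has measure zero. Hence, if our set has positive measure, it has an interior point.

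After conjugating $\sigma$, we may then assume that $y^{-1}\sigma y\in H$ for all $y$ in an open subgroup $G_1$. Fix $y\in G_1$ and put $h=y^{-1}\sigma y$. The map $z\mapsto h^{-1}z^{-1}hz$ sends $G_1$ into $H$. Differentiating at $z=1$ gives $(1-\operatorname{Ad}h^{-1})\mathfrak g\subset\mathfrak h$. That is,
$$\operatorname{Ad}(y^{-1})\,(1-\operatorname{Ad}\sigma^{-1})\,\mathfrak g\subset\mathfrak h\qquad\text{for all }y\in G_1.$$

The span of these subspaces is stable under $\operatorname{Ad}G_1$, so it is an ideal. It lies in $\mathfrak h$, so it is zero. Thus $\operatorname{Ad}\sigma=1$, and hence $\sigma=1$. ∎

Now take $X$ and $G$ as in Theorem A. Call an open subgroup $U$ *good* if $X_U$ has a quotient of general type. Open subgroups of good subgroups are good.

**Proposition 5.2.** *Every closed non-open subgroup $H\subset G$ lies in a good open subgroup.*

*Proof.* Put $\mathfrak g=\operatorname{Lie}G$. Let $\mathfrak a$ be the largest ideal of $\mathfrak g$ contained in $\operatorname{Lie}H$. Since $H$ is not open, $\mathfrak a\ne\mathfrak g$.

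The algebra $\mathfrak g$ has finitely many ideals, so the stabilizer of $\mathfrak a$ in $G$ is open. It contains $H$. Replace $G$ by this stabilizer and $X$ by the corresponding cover. Then replace $G$ and $H$ by their images in $\operatorname{Aut}(\mathfrak g/\mathfrak a)$. This is harmless, because the preimage of a good subgroup is good. We are now in the situation of Lemma 5.1, with $\mathfrak g\ne0$.

The image $\Lambda$ of the topological fundamental group is dense in $G$. So its Zariski closure contains $\operatorname{Aut}(\mathfrak g)^\circ$. Choose a field embedding $\mathbb Q_p\hookrightarrow\mathbb C$, and take $\Sigma$ and $\varepsilon$ from Theorem B.

Choose a decreasing sequence of open subgroups $U_j$ with intersection $H$. By density, $\Lambda/(\Lambda\cap U_j)=G/U_j$. Thus $\operatorname{fix}(\sigma,\Lambda\cap U_j)$ is the Haar probability of $\{y:y^{-1}\sigma y\in U_j\}$. By Lemma 5.1, this tends to $0$ for each $\sigma\in\Sigma$. By Theorem B, $U_j$ is good for large $j$. ∎

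*Proof of Theorem A.* Suppose that infinitely many open subgroups are not good. Every open subgroup has only finitely many maximal open subgroups. So there is a strictly decreasing chain of open subgroups
$$G=U_0\supsetneq U_1\supsetneq\cdots,$$
each containing infinitely many open subgroups that are not good.

The intersection of the chain is not open, so it lies in a good subgroup $U$. By compactness, $U_j\subset U$ for large $j$. Then every open subgroup of $U_j$ is good, a contradiction. ∎

**Remark 5.3.** Let $X$ be the universal elliptic curve over $Y_1(4)$, which is a rational surface. Division by powers of $p$ gives a representation with image $\mathbb Z_p^2\rtimes G_0$, where $G_0$ is open in $\mathrm{SL}_2(\mathbb Z_p)$. Its Lie algebra is perfect. The cover attached to $p^j\mathbb Z_p^2\rtimes G_0$ is $[p^j]:X\to X$, so it is rational for every $j$. Thus Theorem A fails for perfect Lie algebras, already in dimension two.

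## 6. Proof of Corollary C

The group $\operatorname{Aut}(\mathcal D)^\circ$ is simple and centre-free, of real rank at least $2$. So it has property (T). By the theorems of Margulis and Baily–Borel, $\Lambda\backslash\mathcal D$ is quasi-projective.

Let $X$ be its Zariski open subset over which $\Lambda$ acts freely. We get a surjection $\pi_1(X)\to\Lambda$, and $X_{\Lambda'}$ is a dense open subset of $\Lambda'\backslash\mathcal D$. By Borel's density theorem, the adjoint representation satisfies the hypothesis of Theorem B.

This representation is big. Indeed, suppose a positive-dimensional subvariety had finite monodromy. A finite cover of its normalization would then map nonconstantly to the bounded domain $\mathcal D$, which is impossible.

Take $\Sigma$ and $\varepsilon$ from Theorem B. If the corollary fails, there are $\sigma\in\Sigma$ and subgroups $\Lambda_j$ of strictly increasing index with $\operatorname{fix}(\sigma,\Lambda_j)>\varepsilon$. These lattices have different covolumes, so they are pairwise non-conjugate.

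For pairwise non-conjugate lattices in such a group, [ABB+, Theorem 1.5] states the following. For each $R$, the locus of injectivity radius less than $R$ in $\Lambda_j\backslash\mathcal D$ has relative volume tending to zero.

Choose a small ball $\Omega\subset\mathcal D$ disjoint from its nontrivial $\Lambda$-translates. Choose $R$ larger than the displacement of $\sigma$ on $\Omega$. The quotient $\Lambda_j\backslash\mathcal D$ contains $[\Lambda:\Lambda_j]$ disjoint copies of $\Omega$, indexed by the cosets $\Lambda_j\gamma$. If $\gamma\sigma\gamma^{-1}\in\Lambda_j$, the corresponding copy has injectivity radius less than $R$ everywhere.

The relative volume in question is therefore at least $\varepsilon\operatorname{vol}(\Omega)/\operatorname{vol}(\Lambda\backslash\mathcal D)$. This is a contradiction. ∎

## 7. Arithmetic consequences

From now on we assume (BL).

### Proof of Theorem D for rational points

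We first note that if $Y$ is geometrically integral over $k$ and $Y_{\mathbb C}$ has a quotient of general type, then $Y(k)$ is not dense. To see this, spread the quotient map out over a $\bar k$-variety and specialize at a general closed point. The map stays dominant. The target stays of general type, by upper semicontinuity of plurigenera. The specialized map is defined over a finite extension of $k$, where (BL) applies.

By Theorem A, there is $N\ge1$ such that every open subgroup of $\overline\Pi$ of index greater than $N$ is good. Let $\mathcal U$ be the set of open subgroups of $\Pi$ that are maximal among those of index greater than $N$. Each is a maximal open subgroup of a subgroup of index at most $N$. So $\mathcal U$ is finite.

Suppose $x\in X(k)$ and $[\Pi:\Pi_x]>N$, where the index may be infinite. Then $\Pi_x\subset U$ for some $U\in\mathcal U$, and $x$ lifts to $X_U(k)$.

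Since $x$ is rational, $\Pi_x\overline\Pi=\Pi$, and so $U\overline\Pi=\Pi$. Hence $X_U$ is geometrically connected. Geometrically it is the cover attached to $U\cap\overline\Pi$, which has index $[\Pi:U]>N$ in $\overline\Pi$. So $X_U(k)$ is not dense in $X_U$.

Removing the closures of the images of these finitely many sets from $X$ proves the case $d=1$.

### Proof of Theorem D in general

Fix $e\le d$. Let $P_C$ be the set of closed points of degree exactly $e$ with $[\Pi:\Pi_x]>C$. We must show that $P_C$ is not dense for some $C$. Suppose that every $P_C$ is dense.

Let $S$ be the variety of unordered $e$-tuples of distinct points of $X$. It has a universal finite étale cover $q:\tilde S\to S$ of degree $e$, with a map $h:\tilde S\to X$. A point $x\in P_C$ defines a point $[x]\in S(k)$, whose fibre under $q$ is $\operatorname{Spec}k(x)$.

The closures of the sets $\{[x]:x\in P_C\}$ decrease with $C$, so they stabilize. Since the $P_C$ are dense in $X$, the stable closure has an irreducible component $W$ such that $q^{-1}(W)$ dominates $X$. For every $C$, the points $[x]$ with $x\in P_C$ are dense in $W$. In particular, $W$ is geometrically irreducible.

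Replace $W$ by its smooth locus, and put $\tilde W=q^{-1}(W)$. This cover has a connected fibre, so it is connected, and hence irreducible. Since $h:\tilde W\to X$ is dominant, the group
$$\Pi_1=\rho\big(h_*\pi_1^{\text{ét}}(\tilde W)\big)$$
has finite index $c$ in $\Pi$.

Let $\rho'$ be the representation of $\pi_1^{\text{ét}}(W)$ induced from $\rho\circ h_*$. Pass to a connected finite étale cover of $W_{\bar k}$ that splits $q$. There $\rho'$ becomes a sum of $e$ pullbacks of $\rho$ along maps to $X_{\bar k}$. These maps are all dominant, because the geometric components of $\tilde W$ are Galois conjugate.

So the geometric Lie algebra of $\rho'$ is a subalgebra of $(\operatorname{Lie}\overline\Pi)^e$ that surjects onto each factor. Its radical maps to zero in each factor, so it is semisimple.

Apply the case $d=1$ to $(W,\rho')$. There is $N'$ such that, at all rational points of a dense open subset of $W$, the Galois image has index at most $N'$ in the image of $\rho'$.

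The kernel of $\rho'$ lies in $\pi_1^{\text{ét}}(\tilde W)$. The representation $\rho\circ h_*$ is a summand of the restriction of $\rho'$ to that subgroup. Intersecting with the subgroup and projecting to the summand gives $[\Pi_1:\Pi_x]\le N'$ whenever $[x]$ lies in this dense open subset. Thus $[\Pi:\Pi_x]\le cN'$ for those $x$.

This contradicts the density in $W$ of the points $[x]$ with $x\in P_{cN'}$. ∎

### Proof of Corollary E

Let $f$ be a smooth projective family over a base of finite type over a number field. For (1), let $\mathbb L=R^2f_*\mathbb Z(1)$. For (2), take $f$ to be an abelian scheme, and let $\mathbb L$ be the sheaf of endomorphisms of the first homology of its fibres.

On any smooth subvariety of the base, the connected algebraic monodromy group of $\mathbb L$ is semisimple [De, 4.2.9]. A compact Zariski dense subgroup of a semisimple $\mathbb Q_p$-group is open. So Theorem D applies to the étale local system $\mathbb L\otimes\mathbb Q_p$ on every smooth subvariety, viewed over its field of constants.

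By Noetherian induction, the base is a finite union of smooth connected locally closed strata with the following property. At each point $x$ of degree at most $d$, the group $\Pi_x$ is open in the arithmetic monodromy group of its stratum.

Fix a stratum and a complex embedding of its field of constants. Consider the classes in the fibres of $\mathbb L$ that have finite monodromy orbit and Hodge type $(0,0)$. By the theorem of the fixed part [De, §4.1], they form a local subsystem $\mathbb N$.

Let $x$ be a point of the stratum of degree at most $d$. By the Lefschetz $(1,1)$ theorem, the Hodge classes in $\mathbb L_x$ form the Néron–Severi group of the geometric fibre. In the abelian case, by Riemann's theorem, they form its endomorphism ring.

Each such class is defined over a finite extension of $k(x)$, so it is fixed by an open subgroup of $\Pi_x$. Since $\Pi_x$ is open, the class has finite monodromy orbit. Thus the Néron–Severi group, or the endomorphism ring, equals $\mathbb N_x$. Its isomorphism class is constant on the stratum, including the intersection form or ring structure.

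This proves (1). It also proves that only finitely many geometric endomorphism rings occur in degree at most $d$ in any one projective abelian scheme.

For (2), use the scheme of linearly rigidified principally polarized abelian varieties of dimension $8g$ [GIT, Proposition 7.3]. It has finite type over $\mathbb Q$. Every principally polarized abelian variety of that dimension over $K$ is the fibre over a $K$-point.

By Zarhin's trick [Za], $A'=(A\times A^\vee)^4$ has a principal polarization over $K$. So the ring $R=\operatorname{End}(A'_{\bar K})$ has finitely many possibilities. For a suitable idempotent $\iota\in R$,
$$\operatorname{End}(A_{\bar K})\cong\iota R\iota\cong\operatorname{End}_R(\iota R).$$
The ring $R$ is an order in a semisimple $\mathbb Q$-algebra. By the Jordan–Zassenhaus theorem, there are finitely many isomorphism classes of $R$-modules $\iota R$. This proves (2).

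Rémond [Re, Theorem 1.1] proved that (2), for all $g$ and $d$, implies (3). Orr, Skorobogatov and Zarhin [OSZ] proved that it implies (4). ∎
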